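\documentclass[prl,onecolumn,amsmath,amssymb]{revtex4}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Exact closure of the moment equations of a dilute Bose gas at finite
temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve the many-body dynamics of a trapped three-dimensional Bose gas in the
Gross-Pitaevskii limit, for any fixed ratio $T/T_c$, starting from the
interacting Gibbs state. The moment equations are proved to close without any
ansatz. The thermal cloud moves as an ideal gas, and the condensate obeys the
Gross-Pitaevskii equation with a fraction $1-(T/T_c)^3$ of the atoms. The trap
may have any anisotropy, and the gas may be driven with any amplitude by a
localized potential or through its scattering length. For a spherical trap with
arbitrary time dependence we also obtain the first two orders of the width of
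the whole cloud. After a quench the leading one oscillates without damping at
twice the trap frequency, on both sides of $T_c$.
\end{abstract}

\maketitle

Shape oscillations gave one of the earliest quantitative tests of the theory of
trapped condensates \cite{jin96}. At low temperature their frequencies follow
from the Gross-Pitaevskii (GP) equation \cite{stringari}. Closer to the critical
temperature $T_c$ a finite fraction of the atoms is uncondensed, and the modes
shift and decay \cite{jin97}. This regime has been described with the Popov
approximation \cite{dodd}, with kinetic equations \cite{zng} and with second
order perturbation theory \cite{morgan}. Garc\'{\i}a-Ripoll \cite{gr} proposed
to follow instead the moments of the entire gas. For a contact interaction his
equations close in a symmetric two-dimensional trap, where they give the
undamped mode at $2\omega$ of Ref.~\cite{pr}. In three dimensions he closed them
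by assuming that the interaction energy is inversely proportional to the volume
of the cloud. Each of these three-dimensional theories relies on a truncation
whose error has not been controlled.

Controlled results exist in three neighboring situations. For a \emph{fully
condensed} gas, the time dependent GP equation has been derived from the
$N$-body Schr\"odinger equation \cite{esy,pickl,bos}. For a dilute gas \emph{in
equilibrium} at $T\sim T_c$, Deuchert, Seiringer and Yngvason \cite{dsy} proved
that a GP condensate coexists with an ideal thermal cloud. Finally, Caporaletti,
Deuchert and Schlein \cite{cds} obtained the dynamics at $T\sim T_c$ for a
\emph{weak, long ranged} interaction $v(x)/N$. Their initial states are
perturbed quasi-free states, released from traps that grow no faster than
$|x|^{3/2}$. To our knowledge the dynamics of a dilute gas at $T\sim T_c$, with
strong collisions and a harmonic trap, has remained open (see Ref.~\cite{dnr}
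for a recent account of the literature). The difficulty is that the thermal
cloud has an energy of order $N^{4/3}$, while the known derivations need the
energy to be of order $N$.

Here we solve that problem. We measure the excitation of the gas by its free
energy, which stays within $O(N)$ of that of the ideal gas. With this bound the
two-body terms of the moment equations can be computed exactly as $N\to\infty$.
A stability estimate then shows that the closed equations have a single
solution. In the last part we apply the result to the breathing of the whole
cloud and to the temperature dependence of the frequencies, and we compare with
Refs.~\cite{gr,dodd}.


\textbf{The model.-} We set $\hbar$, $k_B$ and the atomic mass to one, and
consider $N$ bosons in $\mathbb{R}^3$ with
\begin{equation}
 \label{H}
 \hat H(t)=\sum_j\left[h_j+U(t,x_j)\right]+\hat J(t),\qquad
 \hat J(t)=\sum_{j<k}v_N(t,x_j-x_k),\qquad v_N(t,x)=N^2v(t,Nx).
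\end{equation}
Here $h=-\frac12\Delta+V$ and $V=\frac12\sum_i\omega_i^2x_i^2$, with arbitrary
$\omega_i>0$. Time runs over any fixed interval $[0,t_*]$. The drive $U$ is
real, smooth and bounded with all its derivatives, and $U$ and $\partial_tU$
vanish at infinity uniformly in $t$. The interaction is radial, nonzero and
smooth in $t$, with
\begin{equation}
 0\le v\le C(1+|x|)^{-4},\qquad |\partial_t^jv|\le C_jv\quad(j\ge1).
\end{equation}
Neither $U$ nor $v$ is assumed small. The gas starts in the canonical Gibbs
state of $\sum_jh_j+\hat J(0)$ at temperature
\begin{equation}
 T=\tau T_c,\qquad T_c=\left[N\omega_1\omega_2\omega_3/\zeta(3)\right]^{1/3},
\end{equation}
and we let $N\to\infty$ with $\tau>0$ fixed. The one-particle density matrix at
time $t$ is $\gamma_t$, with $\Tr\gamma_t=N$.

Let $f=1-w$ solve $(-\Delta+v)f=0$ with $f\to1$ at infinity. The coupling
constant is $g(t)=\int vf=4\pi a(t)$, where $a/N$ is the scattering length of
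$v_N$. The GP energy and equation are
\begin{equation}
 \label{gp}
 \mathcal{E}_t(u)=\langle u,(h+U)u\rangle+\frac g2\|u\|_4^4,\qquad
 i\partial_t\phi=L_\phi\phi,\qquad L_u=h+U+g|u|^2 .
\end{equation}
The initial value $\phi_0\ge0$ minimizes the energy
$\mathcal{E}_{\rm eq}$, defined with $U=0$ and $g=g(0)$, under the constraint
$\|\phi_0\|^2=m:=\max(1-\tau^3,0)$. Equation (\ref{gp}) is defocusing and energy
subcritical, and its energy grows at most exponentially. By the standard theory
\cite{carles}, $\phi_t$ is a Schwartz function that depends smoothly on $t$.

The ideal thermal cloud is $\gamma_{\rm th}=n(h-\mu)$, with
$n(E)=(e^{E/T}-1)^{-1}$. We take the largest $\mu\le0$ for which
$\Tr\gamma_{\rm th}\le N-N^{3/5}$. Since
$\Tr\,n(h)=\sum_{j\ge1}\prod_i[2\sinh(j\omega_i/2T)]^{-1}=\tau^3N+o(N)$ and
$n(h-\mu)\le e^{\mu/T}n(h)$, we have $\Tr\gamma_{\rm th}=(1-m)N+o(N)$ and
$|\mu|\le CT$.

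We will prove that, for every $t$ and in trace norm,
\begin{equation}
 \label{main}
 \lim_{N\to\infty}\frac1N\Big\|\gamma_t-\gamma_{\rm th}
 -N|\phi_t\rangle\langle\phi_t|\Big\|_1=0 .
\end{equation}
We will also find the short range two-body moments. Call \emph{profile} a real
radial function $q(t,x)$ with $|q|+|\partial_tq|\le Cv$, and put
$q_N=N^2q(t,Nx)$. Then
\begin{equation}
 \label{main2}
 \frac1N\Big\langle\sum_{j<k}q_N(x_j-x_k)\Big\rangle\rightharpoonup
 \frac12\Big(\int qf^2\Big)\|\phi_t\|_4^4 .
\end{equation}
The arrow $\rightharpoonup$ means that the sequence is uniformly bounded and
converges after integration against any integrable function of time.

Throughout, $C$ denotes constants independent of $N$ and $t$. We represent the
mixed state by a unit vector $\Psi$, symmetric in $x_1,\dots,x_N$ and with one
auxiliary index, and we write $v_{jk}=v_N(x_j-x_k)$ and $f_N=f(Nx)$.

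A few facts about the two-body problem will be needed. For a profile $q$, let
$y$ be the decaying solution of $(-\Delta+v)y=q$. For $q=v$ it is $w$, and in
general $|y|+|\partial_ty|\le Cw$ by the maximum principle. Newton's theorem,
applied to $-\Delta y=q-vy$, gives $|y|\le C/(1+|x|)$ and
$|\nabla y|\le C/(1+|x|)^2$. It also shows that $y$ and its gradient behave at
infinity like those of $c_q/4\pi|x|$, where $c_q=\int(q-vy)=\int qf$. An
integration by parts, and the derivative of
$g=\int v-\langle v,(-\Delta+v)^{-1}v\rangle$, give
\begin{equation}
 \label{g}
 g=\int\left(|\nabla w|^2+vf^2\right),\qquad \dot g=\int\dot vf^2 .
\end{equation}
Fix a smooth radial cutoff $0\le\eta\le1$, equal to one for $|x|\le\frac12$ and
to zero for $|x|\ge1$. For $0<\ell<1$, the function
$y^\ell(x)=y(Nx)\eta(x/\ell)$ satisfies
\begin{subequations}
\label{corr}
\begin{eqnarray}
 N(-\Delta+v_N)y^\ell&=&Nq_N-c_q\delta_\ell+o(1),\label{corra}\\
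 \|Ny^\ell\|_2+\|N\partial_ty^\ell\|_2&\le&C\sqrt\ell,\qquad
 \|N\nabla y^\ell\|_1\le C\ell.\label{corrb}
\end{eqnarray}
\end{subequations}
The error vanishes uniformly in $x$ as $N\to\infty$ at fixed $\ell$. The
function $\delta_\ell=\ell^{-3}\delta_1(x/\ell)$ is defined by
$\Delta(\eta/4\pi|x|)=\delta_1-\delta$. It is smooth, compactly supported and
has integral one.


\textbf{The thermal cloud.-} Let $\Omega(A)=T\,\Tr\ln(1-e^{-A/T})$, and let $S$
be the von Neumann entropy of the gas, which is conserved. As in the relative
entropy method \cite{yau}, we follow the excess free energy per particle,
\begin{equation}
 e_N(t)=\frac1N\left[\langle\hat H(t)\rangle-TS-\mu N-\Omega(h-\mu)\right].
\end{equation}
Our first task is to bound its initial value,
\begin{equation}
 \label{upper}
 \limsup_{N\to\infty}\left[e_N(0)-N^{-1}\Tr\,U(0)\gamma_0\right]
 \le\mathcal{E}_{\rm eq}(\phi_0).
\end{equation}
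For a spherical trap this is contained in Ref.~\cite{dsy}. We use a simplified
form of the trial state of that work.

Take a real $\varphi\in C_c^\infty$ with $\|\varphi\|^2=m'>m$, supported in
$|x|<R$. Let $h_D$ be $h$ on $|x|>R+1$ with Dirichlet conditions. Then
$0\le\Tr e^{-sh}-\Tr e^{-sh_D}\le Cs^{-3/2}$. For $s\le1$ this follows from the
Feynman-Kac formula, because only loops that touch the ball contribute. For
$s\ge1$ both traces decay exponentially. Expanding in powers of $e^{-h/T}$ we
find $\Omega(h_D-\mu)=\Omega(h-\mu)+O(T^{5/2})$, and $T^{5/2}=o(N)$. The particle
number $k$ in the ideal grand canonical state of $h_D-\mu$ has mean
$\bar k=\Tr\gamma_{\rm th}-O(T^{3/2})\le N-N^{3/5}$ and variance $O(T^3)=O(N)$.

We condition this state on $|k-\bar k|\le N^{3/5}$, an event whose probability
tends to one. The other $N-k\le m'N$ atoms are placed in the interacting
Dirichlet ground state of $|x|<R$. If $\mu\ne0$ then $N-k\le3N^{3/5}$, so that
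always $\mu k=\mu N+o(N)$. The ideal part of the free energy is therefore
$\mu N+\Omega(h-\mu)+o(N)$. The ideal density is at most $CT^{3/2}$ and
$\int v_N\le C/N$, so by Wick's theorem the outer atoms have interaction energy
$O(T^{3/2})$. Their interaction with the inner ones is $O(1)$ by the decay of
$v$.

The inner energy increases with the number of atoms. We bound it with the
function $\prod_j\varphi(x_j)\prod_{j<k}[1-w^\ell(x_j-x_k)]$ of
$\lfloor m'N\rfloor$ variables, in the manner of Ref.~\cite{lsy}. Since
$\prod_k(1-w^\ell_{jk})^2\ge1-2\sum_kw^\ell_{jk}$ and $N\int w^\ell\le C\ell^2$,
dropping the pair factors of up to three given atoms changes the norm by a
factor $1+O(\ell^2)$. The terms with two different gradients are $O(\ell)$ per
atom by (\ref{corrb}). The remaining pair term
$N[|\nabla w^\ell|^2+v_N(1-w^\ell)^2]$ tends to $g\delta$ by (\ref{g}). The inner
energy is thus at most $N[\mathcal{E}_{\rm eq}(\varphi)+C\ell+o(1)]$. The Gibbs
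state minimizes the free energy, so $\ell\to0$ and $\varphi\to\phi_0$ give
(\ref{upper}).

We next extract information from $e_N(t)$. The Gibbs variational principle for
the ideal gas with one-particle Hamiltonian $h-\mu-A>0$ reads
\begin{equation}
 \label{gibbs}
 \Tr(A+U)\gamma_t+\langle\hat J\rangle\le
 Ne_N(t)+\Omega(h-\mu)-\Omega(h-\mu-A).
\end{equation}
We use three choices of $A$. The first is $A=0$. Together with
$N\dot e_N=\Tr\,\dot U\gamma_t+\langle\partial_t\hat J\rangle$, the bound
$|\dot v|\le Cv$ and Gronwall's lemma, it gives
\begin{equation}
 \label{apriori}
 |e_N|+|\dot e_N|\le C,\qquad \|v_{12}^{1/2}\Psi\|^2\le C/N .
\end{equation}

The second is $A=(1-\epsilon)h_\chi$, where
$h_\chi=-\frac12\nabla\cdot\chi^2\nabla+\chi^2V$ and $\chi\in C_c^\infty$,
$0\le\chi\le1$. The operator $h-A\ge\epsilon h$ is uniformly elliptic. Testing
its eigenvalue equation $(h-A)\psi=E\psi$ with $\chi^2\psi$ gives
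$\langle\psi,h_\chi\psi\rangle\le CE\int_{{\rm supp}\chi}|\psi|^2$, since $E$ is
bounded away from zero. Its heat kernel obeys Nash's bound
$e^{-s(h-A)}(x,x)\le Cs^{-3/2}$ \cite{nash}. By the concavity of $\Omega$ and
$En(E)\le Te^{-E/2T}$,
\begin{equation}
 \Omega(h-\mu)-\Omega(h-\mu-A)\le\Tr\,A\,n(h-\mu-A)\le
 CT\int_{{\rm supp}\chi}e^{-(h-A)/2T}(x,x)\,dx\le C_{\epsilon,\chi}T^{5/2}.
\end{equation}
Taking first $\epsilon=\frac12$, and then $\epsilon\to0$ after $N\to\infty$, we
get
\begin{equation}
 \label{local}
 \Tr\,h_\chi\gamma_t\le C_\chi N,\qquad
 \Tr(h_\chi+U)\gamma_t+\langle\hat J\rangle\le Ne_N(t)+o(N).
\end{equation}
Thus any bounded region holds only an energy $O(N)$. If $P_E$ projects on
$h\le E$ and $Q_E=1-P_E$, a useful consequence is
\begin{equation}
 \label{compact}
 \|(Q_E\chi)_1\Psi\|^2\le C_\chi/E .
\end{equation}

The third choice is $A=sX$ with $s=E/2$, where $X=Q_EXQ_E$ is Hermitian and
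$\|X\|\le1$. For $0\le s\le E/2$ we have $h-\mu-sX\ge h/2$. In the eigenbasis of
this operator, with eigenvalues $E_j$,
\begin{equation}
 \Big|\frac{d^2}{ds^2}\Omega(h-\mu-sX)\Big|=
 \sum_{jk}|X_{jk}|^2\Big|\frac{n(E_j)-n(E_k)}{E_j-E_k}\Big|
 \le2\,\Tr|n'(h/2)|\le CT^2 .
\end{equation}
Hence (\ref{gibbs}) gives $E\,\Tr X(\gamma_t-\gamma_{\rm th})\le CN+CE^2T^2$.
The supremum over $X$ yields
\begin{equation}
 \label{high}
 \limsup_{N\to\infty}N^{-1}\|Q_E(\gamma_t-\gamma_{\rm th})Q_E\|_1\le C/E ,
\end{equation}
so the high modes remain those of the ideal gas.


\textbf{The moment equations.-} A one-particle observable $K$ obeys the exact
equation
\begin{equation}
 \label{exact}
 \frac d{dt}\langle K_1\rangle=\langle\dot K_1\rangle
 +i\langle[h+U,K]_1\rangle+i(N-1)\langle[v_{12},K_1]\rangle .
\end{equation}
Call \emph{test operator} a finite sum $\Gamma$ of terms $|F\rangle\langle G|$
acting on the first $k$ particles, with $F,G\in C_c^\infty(\mathbb{R}^{3k})$.
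Integrating $v_N$ over $x_j$ shows that $\|v_{jl}^{1/2}\Gamma\Psi\|^2\le C/N$
for $j\le k$. With (\ref{apriori}) and the Schwarz inequality, the time
derivative of $\langle\Gamma\rangle$ is then bounded uniformly in $N$. We may
pass to a subsequence along which all these moments converge at every $t$, and
$e_N(t)\to e(t)$. It suffices to prove (\ref{main}) and (\ref{main2}) for such
subsequences.

The weak quantum de Finetti theorem \cite{an,lnr} states that, when all reduced
density matrices of a sequence of bosonic states converge weakly, there is a
unique phase invariant probability measure on the ball $\|u\|\le1$ of $L^2$ such
that
\begin{equation}
 \label{definetti}
 \langle\Gamma\rangle\to\E_t\langle u^{\otimes k},\Gamma u^{\otimes k}\rangle
\end{equation}
for every compact $k$-particle operator. Here $\E_t$ is the average over $u$ at
time $t$. By (\ref{compact}), the limit also holds for multiplication by a
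bounded function of $x_1$ that vanishes at infinity, such as $U$, $\dot U$ or
$\chi^2V$.

It does not apply to the last term of (\ref{exact}), which probes distances of
order $1/N$. For a two-particle test operator define
$b(x)=(\Gamma\,u\otimes u)(x,x)$. We claim that, for every profile,
\begin{equation}
 \label{closure}
 N\langle q_N(x_1-x_2)\Gamma\rangle\rightharpoonup
 \Big(\int qf\Big)\,\E_t\int\bar u^2b .
\end{equation}
The proof shows that the difference between the two sides is the time derivative
of a small moment. Correcting an observable with a scattering solution is an
idea we take from Pickl \cite{pickl}.

It is enough to treat $\Gamma=|F\rangle\langle G|$. Put
$Y=Ny^\ell(x_1-x_2)F$ and $\hat O=|Y\rangle\langle G|$. By (\ref{corrb}),
\begin{equation}
 \|Y\|^2+\|\dot Y\|^2+\sup_{x_1}\int|Y|^2dx_2+\sup_{x_2}\int|Y|^2dx_1\le C\ell .
\end{equation}
In $[\hat H,\hat O]$ only the terms of $\hat H$ that contain particle 1 or 2
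survive. Those that involve a third particle are small. Indeed,
\begin{equation}
 \|v_{13}^{1/2}\hat O\Psi\|^2\le\|v_N\|_1\|G\|^2\sup_{x_1}\int|Y|^2dx_2
 \le\frac{C\ell}N ,
\end{equation}
and the same bound holds for $\hat O^\dagger$, with $Y$ and $G$ exchanged, and
for $v_{23}$. With (\ref{apriori}) this gives
$N|\langle[v_{13}+v_{23},\hat O]\rangle|\le C\sqrt\ell$.

There remains $H_{12}=(h+U)_1+(h+U)_2+v_{12}$. We have
$|\langle\hat OH_{12}\rangle|\le C\sqrt\ell$, because $G$ is smooth and
$\|v_{12}^{1/2}G\|\,\|v_{12}^{1/2}\Psi\|\le C/N$. In the opposite order,
\begin{equation}
 H_{12}Y=N[(-\Delta+v_N)y^\ell]F-N\nabla y^\ell\cdot(\nabla_1-\nabla_2)F
 +Ny^\ell[(h+U)_1+(h+U)_2]F .
\end{equation}
The third term has norm $O(\sqrt\ell)$. In the second we move the gradient off
$y^\ell$ by a partial integration in $x_1$. By (\ref{local}),
$\nabla_1\Psi$ has bounded norm on the support of $F$, so this term also
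contributes $O(\sqrt\ell)$. Inserting (\ref{corra}) in the first term, we obtain
\begin{equation}
 -i\frac d{dt}\langle\hat O\rangle=N\langle q_N\Gamma\rangle
 -c_q\langle\delta_\ell(x_1-x_2)\Gamma\rangle+O(\sqrt\ell)+o(1).
\end{equation}
Integrate against a smooth function of time with compact support in $(0,t_*)$.
The left side gives $O(\sqrt\ell)$. We let $N\to\infty$, using (\ref{definetti})
for the compact operator $\delta_\ell\Gamma$, and then $\ell\to0$. Since
$N\langle q_N\Gamma\rangle$ is uniformly bounded, (\ref{closure}) follows.


\textbf{The interaction energy.-} We now compare $e(t)$ with the GP energy of
the limit. Their difference is
\begin{equation}
 D(t)=e(t)-\E_t\,\mathcal{E}_t(u).
\end{equation}
We claim that $D$ is finite and nonnegative. Moreover, for every two-particle
test operator, the remainder $\Psi'=\Psi-f_N(x_1-x_2)\Gamma\Psi$ satisfies
\begin{equation}
 \label{defect}
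 \limsup_{N\to\infty}N\|v_{12}^{1/2}\Psi'\|^2\le2D(t)+g\,\E_t\|u^2-b\|^2 .
\end{equation}
The proof completes squares around the scattering solution, a device used for
ground states in Refs.~\cite{bfs,nnrt}.

Choose an orthonormal basis $\{\psi_j\}\subset C_c^\infty$ of $L^2$ whose span is
dense in $H^1$, and let $\Pi$ project on finitely many of its elements. Define
\begin{equation}
 \Xi=(\Pi\nabla)_1\Psi-\sum_{k\ge2}\nabla w^\ell(x_1-x_k)\,\Gamma_{1k}\Psi ,
\end{equation}
where $\Gamma_{1k}$ acts on particles 1 and $k$. If $\chi=1$ on a large enough
ball, then
$\|\chi(x_1)\nabla_1\Psi\|^2\ge2\,{\rm Re}\langle\nabla_1\Psi,\Xi\rangle-\|\Xi\|^2$.
In the linear term we integrate by parts and use
$N\Delta w^\ell=-Nv_Nf_N+g\delta_\ell+o(1)$, which follows from (\ref{corra}).
The piece $N\langle\Psi,\nabla w^\ell\cdot\nabla_1\Gamma\Psi\rangle$ is
$O(\sqrt\ell)$, as above. In $\|\Xi\|^2$, the mixed terms are $O(\ell)$ and those
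with $k\ne k'$ are $O(\ell^2)$, by Young's inequality and (\ref{corrb}). Hence
\begin{equation}
 \|\chi(x_1)\nabla_1\Psi\|^2\ge\|(\Pi\nabla)_1\Psi\|^2
 -2N{\rm Re}\langle v_{12}f_N\Gamma\rangle
 +2g\,{\rm Re}\langle\delta_\ell\Gamma\rangle
 -N\|\nabla w^\ell\,\Gamma\Psi\|^2-C\sqrt\ell-o(1).
\end{equation}
On the other hand, any profile satisfies the identity
\begin{equation}
 \label{square}
 N\langle q_N\rangle=N\langle\Psi',q_N\Psi'\rangle
 +2N{\rm Re}\langle q_Nf_N\Gamma\rangle
 -N\langle\Gamma^\dagger q_Nf_N^2\Gamma\rangle .
\end{equation}
We add it with $q=v$, and the singular linear terms cancel. By (\ref{g}), the two
terms quadratic in $\Gamma$ tend together to $-g\,\E_t\|b\|^2$. We insert the
result in (\ref{local}) and let $N\to\infty$ and then $\ell\to0$. Finally we let
$\chi\uparrow1$ and $\Pi\uparrow1$, by monotone convergence. This gives
\begin{equation}
 \label{liminf}
 e(t)\ge\frac12\limsup_{N\to\infty}N\|v_{12}^{1/2}\Psi'\|^2
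 +\E_t\Big[\langle u,(h+U)u\rangle
 +\frac g2\Big(2\,{\rm Re}\int\bar u^2b-\|b\|^2\Big)\Big].
\end{equation}
In particular $u\in H^1\subset L^4$ almost surely.

Now take a finite sum $\Gamma=\sum_j|F_j\rangle\langle G_j|$ with
$F_j(x,x)=\psi_j(x)$ and $G_j=\psi_j(x_1)\delta_\epsilon(x_1-x_2)$. As
$\epsilon\to0$, $b$ tends boundedly to $\Pi(u^2)$, and the last parenthesis in
(\ref{liminf}) tends to $\|\Pi(u^2)\|^2$. This increases to $\|u\|_4^4$ as
$\Pi\uparrow1$. Therefore $D\ge0$ and $\E_t\|u\|_4^4\le C$, and (\ref{liminf})
becomes (\ref{defect}). By dominated convergence, the same choice makes
$\int\E_t\|u^2-b\|^2dt$ as small as we wish.

With this choice we return to (\ref{square}) for a general profile. The first
term on the right is bounded through (\ref{defect}). The second is given by
(\ref{closure}) for the profile $qf$, and the third by (\ref{definetti}). For any
bounded function $\theta(t)$ we conclude that
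\begin{equation}
 \label{twobody}
 \limsup_{N\to\infty}\Big|\int\theta\Big[N\langle q_N\rangle
 -\Big(\int qf^2\Big)\E_t\|u\|_4^4\Big]dt\Big|\le C\int|\theta|D\,dt .
\end{equation}

We can now write the closed moment equations,
\begin{subequations}
\label{closed}
\begin{eqnarray}
 \dot e&\le&\E_t(\partial_t\mathcal{E}_t)(u)+CD,\label{closeda}\\
 \frac d{dt}\E_t\langle u,Ku\rangle&=&
 \E_t\left[\langle u,\dot Ku\rangle+2\,{\rm Im}\langle Ku,L_uu\rangle\right].
 \label{closedb}
\end{eqnarray}
\end{subequations}
They hold at almost every $t$. The operator $K$ is any Hermitian operator of
finite rank built from Schwartz functions that are smooth in time.
Equation~(\ref{closeda}) is (\ref{twobody}) with $q=\dot v$, combined with
(\ref{g}).

For (\ref{closedb}), consider first $K=|\alpha\rangle\langle\beta|$ with fixed
$\alpha,\beta\in C_c^\infty$, and take $\chi=1$ near the support of $\alpha$. By
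the decay of $v$, we may insert $\chi(x_2)^2$ in $N\langle v_{12}K_1\rangle$ with
an error $o(1)$. For any vector $\Phi$ we have
$N|\langle\Psi,v_{12}K_1\Phi\rangle|\le C\|\Phi\|$. So by (\ref{compact}) we may
replace $\chi^2$ by $\chi P_E\chi$ with an error $O(E^{-1/2})$. Since
$K\otimes\chi P_E\chi$ is a test operator, (\ref{closure}) with $q=v$, followed
by $E\to\infty$, gives
$N\langle v_{12}K_1\rangle\rightharpoonup g\,\E_t\langle|u|^2u,Ku\rangle$. We
insert this limit and its adjoint in (\ref{exact}). The bound
$\E_t\|u\|_4^4\le C$ extends the result to general $K$ by density.


\textbf{Asymmetric traps.-} We solve (\ref{closed}) without using any symmetry
of the trap. The argument is of the weak-strong uniqueness type \cite{bds}, and
it rests on the identity
\begin{equation}
 \label{identity}
 \mathcal{E}(u)=\langle u,L_\phi u\rangle
 +\frac g2\big\||u|^2-|\phi|^2\big\|^2-\frac g2\|\phi\|_4^4 .
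\end{equation}

We begin at $t=0$. From (\ref{upper}) we have
$D(0)+\E_0\,\mathcal{E}_{\rm eq}(u)\le\mathcal{E}_{\rm eq}(\phi_0)$. If $m=0$
this forces $D(0)=0$ and $u=0$. If $m>0$, the positive function $\phi_0$ is the
nondegenerate ground state of $h+g\phi_0^2$, with some eigenvalue $\kappa>0$. By
(\ref{identity}), the functional $\mathcal{E}_{\rm eq}(u)-\kappa\|u\|^2$ is
minimal only at $u=\phi_0$, up to a phase. Equation~(\ref{high}) and
$\Tr\gamma_0=N$ give $\E_0\|u\|^2\ge m$. It follows again that $D(0)=0$, and that
$u=\phi_0$ up to a phase, almost surely.

For $t>0$ we write $\phi=\phi_t$, and we let $p_\perp$ project on the orthogonal
complement of $\phi$. With $\Lambda=\sup|U|$, define
\begin{equation}
 M=L_\phi-p_\perp(L_\phi+\Lambda P_{2\Lambda})p_\perp,\qquad
 r_t(u)=\mathcal{E}_t(u)-\langle u,Mu\rangle+\frac g2\|\phi\|_4^4 .
\end{equation}
The operator $M$ has finite rank and is admissible in (\ref{closedb}). From
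(\ref{identity}) and $L_\phi+\Lambda P_{2\Lambda}\ge h/2$ we find
$r_t(\phi)=0$ and
\begin{equation}
 r_t(u)\ge\frac12\langle p_\perp u,h\,p_\perp u\rangle
 +\frac g2\big\||u|^2-|\phi|^2\big\|^2 .
\end{equation}
Fix the phase of $u$ so that $\langle\phi,u\rangle\ge0$, and write
$\xi=u-\phi=\sigma\phi+p_\perp u$ with $\sigma\ge-1$. For $\|u\|\le1$ we have
\begin{equation}
 \int|\phi|^2(|u|^2-|\phi|^2)=\sigma(2+\sigma)\|\phi\|_4^4+O(\|p_\perp u\|),
 \qquad |\xi|^2=|u|^2-|\phi|^2-2\,{\rm Re}\,\bar\phi\xi .
\end{equation}
The first relation bounds $\sigma^2$ by $Cr_t$ when $m>0$, and the second then
bounds $\|\xi\|_4^4$. Thus, for every $m\ge0$,
\begin{equation}
 \label{coercive}
 \|\xi\|^2+\|\xi\|_4^4\le Cr_t(u).
\end{equation}

Consider
$\mathcal{R}=D+\E_tr_t=e-\E_t\langle u,Mu\rangle+\frac g2\|\phi\|_4^4$. By
(\ref{closed}), $\dot{\mathcal{R}}\le\E_tZ_t(u)+CD$, where
\begin{equation}
 Z_t(u)=(\partial_tr_t)(u)-2\,{\rm Im}\langle Mu,L_uu\rangle .
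\end{equation}
This is a phase invariant polynomial of degree four in $u$ and $\bar u$, which we
expand in powers of $\xi$. For smooth $u$ it equals
$\partial_tr_t(u)+dr_t(u)[-iL_uu]$, where $d$ is the real differential. Since
$\phi_t$ is a zero and a minimum of $r_t$, both $r_t(\phi_t)$ and $dr_t(\phi_t)$
vanish at all times. The constant and linear terms of $Z_t$ are therefore
\begin{equation}
 Z_t(\phi_t)=\frac d{dt}r_t(\phi_t)=0,\qquad
 dZ_t(\phi_t)[\xi]=\partial_tdr_t[\xi]+d^2r_t[\xi,\dot\phi_t]
 =\frac d{dt}\big(dr_t(\phi_t)\big)[\xi]=0 .
\end{equation}
The operators $\dot M$ and $hM$ are bounded, $M$ maps $L^2$ into $L^\infty$, and
$\phi$ is bounded. The other terms are thus at most
$C(\|\xi\|^2+\|\xi\|_3^3+\|\xi\|_4^4)$, which is at most $Cr_t(u)$ by
(\ref{coercive}). We arrive at $\dot{\mathcal{R}}\le C\mathcal{R}$ with
$\mathcal{R}(0)=0$. Hence at all times $D=0$, and $u=\phi_t$ up to a phase, almost
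surely. Inserting this in (\ref{twobody}) proves (\ref{main2}).

To finish, let $\Theta=(\gamma_t-\gamma_{\rm th})/N-|\phi_t\rangle\langle\phi_t|$.
Since $\|\gamma_{\rm th}\|\le CT=o(N)$, we have shown that $P_E\Theta P_E\to0$ for
every $E$. By (\ref{high}), $\limsup\|Q_E\Theta Q_E\|_1\le C/E$. The same equation
and $0\le\gamma_t\le N$ give
$\limsup\|P_E\Theta Q_{E'}\|_1\le C\,{\rm rank}(P_E)/\sqrt{E'}$ for $E'>E$. Letting
$E'\to\infty$ and then $E\to\infty$ proves (\ref{main}).


\textbf{Undamped oscillations.-} We now modulate the harmonic trap itself. The
gas is prepared in a spherical trap of frequency $\omega_0$. For $t\ge0$ the
squared frequency is any smooth function $\omega(t)^2$, which need not start at
$\omega_0^2$. Sudden quenches and free expansion are thus included. We take
$U=0$ and a static smooth interaction with $|(x\cdot\nabla)^jv|\le C_jv$, for
instance $v=c(1+|x|^2)^{-3}$ with any $c>0$.

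We use the scaling transformation of Refs.~\cite{kagan},
\begin{equation}
 (\mathcal{U}_tu)(x)=\lambda^{-3/2}e^{i\dot\lambda|x|^2/2\lambda}u(x/\lambda),
 \qquad\ddot\lambda+\omega(t)^2\lambda=\frac{\omega_0^2}{\lambda^3},
 \qquad\lambda(0)=1,\quad\dot\lambda(0)=0 .
\end{equation}
In the time $\int dt/\lambda^2$, it turns the problem into (\ref{H}) with the
fixed trap $\omega_0$ and the interaction $\lambda^2v(\lambda x)$. This
interaction satisfies our hypotheses, and its coupling is $g/\lambda$. The GP
equation transforms in the same way. So (\ref{main2}) holds unchanged, and
(\ref{main}) holds with $\gamma_{\rm th}$ replaced by its ideal evolution
$\mathcal{U}_t\gamma_{\rm th}\mathcal{U}_t^\dagger$. Now $\phi_t$ solves the GP
equation in the trap $\omega(t)$.

The total width $W=\langle\sum_j|x_j|^2\rangle$ is an unbounded observable, and we
obtain it from its own moment equations. With $H=\langle\hat H\rangle$ and the
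profile $q=2v+x\cdot\nabla v$, they are
\begin{equation}
 \label{virial}
 \ddot W+4\omega^2W=4H-2\Big\langle\sum_{j<k}q_N(x_j-x_k)\Big\rangle,\qquad
 \dot H=\frac12\frac{d\omega^2}{dt}W .
\end{equation}
Equation (\ref{g}) gives $\int qf^2=\partial_\lambda(g/\lambda)|_{\lambda=1}=-g$.
The GP width $W_c=\int|x|^2|\phi_t|^2$ and the GP energy obey
\begin{equation}
 \label{virialgp}
 \ddot W_c+4\omega^2W_c=4\mathcal{E}+g\|\phi_t\|_4^4,\qquad
 \dot{\mathcal{E}}=\frac12\frac{d\omega^2}{dt}W_c .
\end{equation}
By (\ref{main2}), the differences $W'=W-NW_c$ and $H'=H-N\mathcal{E}$ solve the
linear system (\ref{virial}) with the two-body term replaced by $Ns_N(t)$, where
$s_N\rightharpoonup0$.

Put $W_{\rm th}=W'(0)$. The initial state is stationary in the trap $\omega_0$,
so $\dot W'(0)=0$. The same equations, applied to the unperturbed trap, give
$H'=\omega_0^2W_{\rm th}+o(N)$ before the modulation starts. Therefore
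$H'(0)=\frac12[\omega(0)^2+\omega_0^2]W_{\rm th}+o(N)$. The solution of the
homogeneous system with these data is $W'=\lambda^2W_{\rm th}$ and
$H'=\frac12(\dot\lambda^2+\omega^2\lambda^2+\omega_0^2/\lambda^2)W_{\rm th}$.
Duhamel's formula then gives, at every time,
\begin{equation}
 \label{width}
 W(t)=\lambda(t)^2\,W_{\rm th}+N\int|x|^2|\phi_t(x)|^2dx+o(N).
\end{equation}

The first term dominates. The density of $\gamma_{\rm th}$ is at most
$CT^{3/2}$, so by (\ref{main}) a finite fraction of the atoms lies at distances of
order $\sqrt T$ or more, and $W_{\rm th}\ge cN^{4/3}$. After a quench to a
constant $\omega>0$,
\begin{equation}
 \label{lambda}
 \lambda^2=\cos^2\omega t+(\omega_0/\omega)^2\sin^2\omega t .
\end{equation}
The three-dimensional cloud thus breathes at $2\omega$, at any amplitude and for
any $\tau>0$. Once the condensate term is subtracted, there is neither a shift
nor a damping down to a relative accuracy $o(N^{-1/3})$.


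\textbf{Temperature dependent frequencies.-} For $\tau<1$, the normalized
function $\phi_t/\sqrt m$ solves the GP equation with coupling $mg$. Temperature
therefore enters the whole nonlinear motion of the condensate through this one
number. In particular, let $\nu_j^{\rm GP}(g)$ be the Bogoliubov frequencies of
the normalized GP ground state. If we take $N\to\infty$ first and a weak drive
afterwards, the condensate oscillates at
\begin{equation}
 \label{freq}
 \nu_j(T)=\nu_j^{\rm GP}\big(g\,[1-(T/T_c)^3]\big),
\end{equation}
for every mode and every anisotropy. Quadrupolar modes, for example, are excited
by $U=\epsilon(t)(x_1^2-x_2^2)\chi(x)$, with $\chi=1$ on as large a ball as we
like. Dodd \emph{et al.} \cite{dodd} observed numerically that the Popov
frequencies are close to those of a pure condensate with the same number of
condensed atoms. Equation (\ref{freq}) shows that this rule is exact for the
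many-body problem in the present limit.

We can also test the closure $\langle\hat J\rangle\propto W^{-3/2}$ that
Ref.~\cite{gr} assumes for a spherical cloud. By (\ref{main2}) and
(\ref{width}), it would require $\|\phi_t\|_4^4\propto\lambda^{-3}$. After a quench
with $\omega\ne\omega_0$, the function $\lambda^{-3}$ is strictly monotonic in
$\cos2\omega t$, so it has a nonzero Fourier component at $2\omega$.
Equation~(\ref{virialgp}) would then be driven at resonance. The width $W_c$ would
be unbounded, which contradicts the conservation of $\mathcal{E}$. That closure is
therefore false for $0<T<T_c$ in this limit. The width is set by the thermal
atoms and the interaction energy by the condensed ones. The cloud accordingly
shows two superposed motions, rather than one frequency that interpolates between
the ideal and condensed values. This agrees qualitatively with the beating of two
monopole modes seen in a spherical trap \cite{straatsma}.


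\textbf{Summary and discussions.-} We have derived the motion of a partially
condensed dilute gas from the $N$-body Schr\"odinger equation and the interacting
Gibbs state. Equation (\ref{main}) extends the equilibrium theorem of
Ref.~\cite{dsy} to driven gases, and the derivations of
Refs.~\cite{esy,pickl,bos} to temperatures of order $T_c$. In contrast to
Ref.~\cite{cds}, it covers strong short range collisions and harmonic
confinement. Equation (\ref{main2}) replaces the ansatz of Ref.~\cite{gr} by an
exact closure, and (\ref{width}) gives the width of the whole cloud with an error
smaller than the contribution of either component.

The method has limits. It gives no rate of convergence, and it treats fixed
times, fixed $g$ and bounded potentials $v$. Landau damping and the shifts caused
by the coupling to the thermal cloud \cite{jin97,zng,morgan} vanish in this limit,
so they are finite-$N$ effects that we do not compute. Finally, our anisotropic
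drives must vanish at infinity. An arbitrary anisotropic modulation of the entire
harmonic trap deforms the thermal cloud at a free energy cost of order $N^{4/3}$,
and that case remains open.

\begin{thebibliography}{99}

\bibitem{jin96} D.~S. Jin \emph{et al.}, Phys. Rev. Lett. \textbf{77}, 420
(1996); M.-O. Mewes \emph{et al.}, \emph{ibid.} \textbf{77}, 988 (1996).

\bibitem{stringari} S. Stringari, Phys. Rev. Lett. \textbf{77}, 2360 (1996).

\bibitem{jin97} D.~S. Jin \emph{et al.}, Phys. Rev. Lett. \textbf{78}, 764
(1997).

\bibitem{dodd} R.~J. Dodd, M. Edwards, C.~W. Clark and K. Burnett, Phys. Rev. A
\textbf{57}, R32 (1998); see also D.~A.~W. Hutchinson, E. Zaremba and A.
Griffin, Phys. Rev. Lett. \textbf{78}, 1842 (1997).

\bibitem{zng} E. Zaremba, T. Nikuni and A. Griffin, J. Low Temp. Phys.
\textbf{116}, 277 (1999); B. Jackson and E. Zaremba, Phys. Rev. Lett.
\textbf{88}, 180402 (2002).

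\bibitem{morgan} S. Giorgini, Phys. Rev. A \textbf{61}, 063615 (2000); S.~A.
Morgan, M. Rusch, D.~A.~W. Hutchinson and K. Burnett, Phys. Rev. Lett.
\textbf{91}, 250403 (2003).

\bibitem{gr} J.~J. Garc\'{\i}a-Ripoll, \emph{Temperature dependent shifts in
collective excitations of a gaseous Bose-Einstein condensate}, arXiv preprint
(September 2001).

\bibitem{pr} L.~P. Pitaevskii and A. Rosch, Phys. Rev. A \textbf{55}, R853
(1997). Renormalizing the contact interaction shifts this mode; see M. Olshanii,
H. Perrin and V. Lorent, Phys. Rev. Lett. \textbf{105}, 095302 (2010).

\bibitem{esy} L. Erd\H{o}s, B. Schlein and H.-T. Yau, Ann. of Math.
\textbf{172}, 291 (2010).

\bibitem{pickl} P. Pickl, Rev. Math. Phys. \textbf{27}, 1550003 (2015).

\bibitem{bos} N. Benedikter, G. de Oliveira and B. Schlein, Comm. Pure Appl.
Math. \textbf{68}, 1399 (2015); C. Brennecke and B. Schlein, Anal. PDE
\textbf{12}, 1513 (2019).

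\bibitem{dsy} A. Deuchert, R. Seiringer and J. Yngvason, Commun. Math. Phys.
\textbf{368}, 723 (2019); arXiv:1803.05180.

\bibitem{cds} M. Caporaletti, A. Deuchert and B. Schlein, Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire \textbf{41}, 995 (2024); arXiv:2203.17204.

\bibitem{dnr} A. Deuchert, M. Napi\'orkowski and B. Ruba, arXiv:2609.12804.

\bibitem{carles} T. Cazenave, \emph{Semilinear Schr\"odinger Equations} (AMS,
Providence, 2003); R. Carles, Commun. Math. Sci. \textbf{9}, 937 (2011).

\bibitem{yau} H.-T. Yau, Lett. Math. Phys. \textbf{22}, 63 (1991).

\bibitem{lsy} E.~H. Lieb, R. Seiringer and J. Yngvason, Phys. Rev. A
\textbf{61}, 043602 (2000).

\bibitem{nash} J. Nash, Amer. J. Math. \textbf{80}, 931 (1958).

\bibitem{an} Z. Ammari and F. Nier, Ann. Henri Poincar\'e \textbf{9}, 1503
(2008).

\bibitem{lnr} M. Lewin, P.~T. Nam and N. Rougerie, Adv. Math. \textbf{254}, 570
(2014). The theorem was applied to the GP hierarchy by T. Chen, C. Hainzl, N.
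Pavlovi\'c and R. Seiringer, arXiv:1307.3168.

\bibitem{bfs} B. Brietzke, S. Fournais and J.~P. Solovej, Commun. Math. Phys.
\textbf{376}, 323 (2020).

\bibitem{nnrt} P.~T. Nam, M. Napi\'orkowski, J. Ricaud and A. Triay,
arXiv:2001.04364.

\bibitem{bds} Y. Brenier, C. De Lellis and L. Sz\'ekelyhidi, Commun. Math. Phys.
\textbf{305}, 351 (2011).

\bibitem{kagan} Yu. Kagan, E.~L. Surkov and G.~V. Shlyapnikov, Phys. Rev. A
\textbf{54}, R1753 (1996); Y. Castin and R. Dum, Phys. Rev. Lett. \textbf{77},
5315 (1996).

\bibitem{straatsma} C.~J.~E. Straatsma \emph{et al.}, Phys. Rev. A \textbf{94},
043640 (2016); arXiv:1608.07248.

\end{thebibliography}

\end{document}
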